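\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\dn}{{\downarrow}}
\newcommand{\ph}{\varphi}

\begin{document}
\title[Garside groups without free subgroups]{Garside groups without free subgroups and set-theoretical solutions of the quantum Yang-Baxter equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Garside monoid is the structure monoid of a finite, non-degenerate, involutive and braided set-theoretical solution of the quantum Yang-Baxter equation if and only if its group of fractions has no non-abelian free subgroup. Moreover, we prove the Tits alternative for Garside groups: every subgroup either contains a non-abelian free group or is finitely generated and virtually abelian. Both results remain true when the Garside element has infinitely many divisors.
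\end{abstract}
\maketitle

\section{Introduction}
Drinfeld \cite{drinf} proposed to study those solutions of the quantum Yang-Baxter equation $R^{12}R^{13}R^{23}=R^{23}R^{13}R^{12}$ which are induced by a permutation of $X\times X$, where $X$ is a set. In this paper, a \textbf{solution} is such a set-theoretical solution $(X,S)$ which is finite, non-degenerate, involutive and braided. Etingof, Schedler and Soloviev \cite{etingof} attach to a solution its structure group, and Chouraqui \cite{chou} shows that this group is Garside. She also proves a converse: a Garside monoid comes from a solution provided it has a presentation with $n$ generators and $n(n-1)/2$ quadratic relations in which no word occurs twice.

We show that all the assumptions on the presentation can be replaced by a single assumption on the abstract group. We also allow the monoid to be \textbf{quasi-Garside}, that is, we do not assume that the Garside element has finitely many divisors. Our main result is:

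\begin{thmA}
Let $M$ be a Garside monoid, or more generally a quasi-Garside monoid, and let $G$ be its group of fractions. The following are equivalent:
\begin{enumerate}
\item[(i)] $M$ is the structure monoid of a solution.
\item[(ii)] $G$ is isomorphic to the structure group of a solution.
\item[(iii)] $G$ is virtually abelian.
\item[(iv)] $G$ is amenable.
\item[(v)] $G$ has no non-abelian free subgroup.
\end{enumerate}
\end{thmA}

In particular, the Bieberbach groups which are Garside are exactly the structure groups, and every Garside structure on a structure group comes from a solution. The proof has two independent parts, (v)$\Rightarrow$(iii) and (iii)$\Rightarrow$(i). The first one applies to all the subgroups of $G$:

\begin{thmB}
Let $H$ be a subgroup of a quasi-Garside group. Then either $H$ contains a non-abelian free group, or $H$ has a subgroup of finite index which is free abelian of finite rank.
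\end{thmB}

By the embedding theorem of McCammond and Sulway \cite{mcsul}, the same alternative follows for all Artin groups of Euclidean type.

The idea behind Theorem B is to treat the lattice of divisibility of $G$ as if it were the set of lattices in a vector space over a valued field. Classes of ideals play the role of subspaces, and they satisfy a chain condition which allows us to follow the strategy of Tits \cite{tits} with no linear representation. For (iii)$\Rightarrow$(i), we use the derivatives of a translation number to construct enough lattice homomorphisms from $G$ to $\R$.

Sections 2 and 3 contain preliminaries on solutions, and on Garside monoids and lattices. In Section 4, we study the classes of ideals. In Section 5, we construct free subgroups, and in Section 6 we prove Theorem B. In Section 7, we treat the virtually abelian case and we prove Theorem A.

Several characterizations of the structure monoids are known. They are the monoids of I-type, by Gateva-Ivanova and Van den Bergh \cite{gateva+van} and Jespers and Okni\'nski \cite{jespers}, and Dehornoy \cite{deh_rc} gives new proofs of this result and of that of \cite{chou}. The closest to Theorem A is due to Rump \cite{rump}, who shows that they are the Garside monoids whose lattice is distributive. These are all conditions on the monoid, while (iii)--(v) depend only on the isomorphism type of $G$. On the side of groups, Garside groups are Helly \cite{huang_osajda}, so their solvable subgroups are virtually abelian \cite{valiunas} (see also \cite{charney,lee}), and the virtually abelian ones are subject to the restrictions found by Hoda \cite{hoda}. Haettel and Osajda \cite{haettel_osajda} prove a fixed point theorem for locally elliptic actions on Helly graphs, which they present as a first step towards the Tits alternative. The alternative is known for linear groups \cite{tits}, and for Artin groups of type FC \cite{martin_prz} and of dimension two \cite{martin}. To our knowledge, neither the Tits alternative for Garside groups nor the implication (iii)$\Rightarrow$(i) was known.

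\section{Solutions and their structure groups}
The definitions in this section are those of \cite{etingof}.

\begin{defn}
Let $X$ be a finite non-empty set and let $S:X^2\to X^2$ be written $S(x,y)=(g_x(y),f_y(x))$. The pair $(X,S)$ is a \textbf{solution} if it is \textbf{non-degenerate} (all the maps $f_x,g_x$ are bijective), \textbf{involutive} ($S^2=\mathrm{id}$) and \textbf{braided} ($S^{12}S^{23}S^{12}=S^{23}S^{12}S^{23}$). Its \textbf{structure monoid} and \textbf{structure group} are the monoid and the group generated by $X$, with a relation $xy=tz$ whenever $S(x,y)=(t,z)$.
\end{defn}

\begin{prop}[\cite{etingof,gateva+van}]\label{prop_ess}
The structure group of a solution $(X,S)$ has a subgroup of finite index which is free abelian of rank $|X|$.
\end{prop}

\begin{thm}[\cite{chou}]\label{thm_chou}
The structure monoid of a solution is Garside. Conversely, let $M=\operatorname{Mon}\langle X\mid R\rangle$ be a Garside monoid with $|X|=n$. Assume that $R$ consists of $n(n-1)/2$ relations between words of length $2$, and that no word occurs twice in $R$. Let $S$ exchange the two sides of each relation and fix the other pairs. Then $(X,S)$ is a solution, with structure monoid $M$.
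\end{thm}

\section{Garside monoids and Garside lattices}
\subsection{Definitions}
We refer to \cite{deh_francais,foundations} for Garside monoids. A monoid is \textbf{atomic} if it is generated by its atoms and, for each element $x$, the supremum $\|x\|$ of the lengths of the decompositions of $x$ into atoms is finite.

\begin{defn}
A non-trivial monoid $M$ is \textbf{quasi-Garside} if it is atomic and cancellative, any two elements have left and right gcds and lcms, and there is an element $\Delta$ whose left and right divisors coincide and generate $M$. It is \textbf{Garside} if in addition $\Delta$ has finitely many divisors. The group of fractions $G$ of $M$ is then called a quasi-Garside (respectively Garside) group.
\end{defn}

We use the following standard facts. The monoid $M$ embeds in $G$, and $\Delta^{-1}M\Delta=M$. The relation $x\le y\Leftrightarrow x^{-1}y\in M$ is a lattice order on $G$, invariant under left multiplication. Every element of $G$ is smaller than some power of $\Delta$.

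Our inductions will leave the class of groups, so we need the following notion, which is close to those used in \cite{haettel,haettel_huang,hirai}. The \textbf{height} of a poset is the supremum of the lengths $m$ of its chains $x_0<\dots<x_m$.

\begin{defn}
A \textbf{Garside lattice} is a lattice $L$ with more than one element, together with an automorphism $\ph$, such that:
\begin{enumerate}
\item[(a)] $x\le\ph x$ for every $x\in L$.
\item[(b)] For all $x,y\in L$, there is an integer $k$ such that $y\le\ph^kx$.
\item[(c)] The supremum $N(L)$ of the heights of the intervals $[x,\ph x]$ is finite.
\end{enumerate}
An \textbf{action} on $L$ is always an action by lattice automorphisms which commute with $\ph$.
\end{defn}

Note that $x<\ph x$ for every $x$, since $\ph x=x$ and (b) would give $L=\{x\}$. The opposite lattice $L^{\mathrm{op}}$, with $\ph^{-1}$, is also a Garside lattice, and $N(L^{\mathrm{op}})=N(L)$.

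\medskip\noindent
\textbf{Example 1:} A quasi-Garside group $G$, with $\ph x=x\Delta$, is a Garside lattice with $N(G)=\|\Delta\|$. The group $G$ acts freely on it by left multiplication.

\medskip\noindent
\textbf{Example 2:} Let $K$ be a complete discretely valued field with valuation ring $\mathcal O$. The $\mathcal O$-lattices in $K^d$, ordered by reverse inclusion, form a Garside lattice, where $\ph$ is the multiplication by a uniformizer. We use this example only as a guide.
\medskip

A subset of $L$ is \textbf{bounded} if it is contained in an interval. An \textbf{ideal} is a non-empty subset which is closed downwards and closed under $\vee$. The ideals $\dn x=\{y: y\le x\}$ are called \textbf{principal}.

\begin{lem}\label{lem_basic}
Let $L$ be a Garside lattice.
\begin{enumerate}
\item[(i)] If $I$ is an ideal and $I\cap\dn\ph x\subseteq\dn x$, then $I\subseteq\dn x$.
\item[(ii)] A chain in $[x,\ph^kx]$ has at most $(N(L)+1)^k$ elements.
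\item[(iii)] A non-empty bounded set has a meet and a join, and these are the meet and the join of a finite subset. An ideal with an upper bound is principal.
\item[(iv)] If a group acting on $L$ has a bounded orbit, then it has a fixed point. If it has a fixed point, then all its orbits are bounded.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Let $y\in I$ and $y\le\ph^mx$ with $m\ge1$. Then $\ph^{1-m}y$ lies in $I\cap\dn\ph x$, so $y\le\ph^{m-1}x$. By iteration, $y\le x$.

(ii) For $y\in[x,\ph^{k+1}x]$, put $y'=y\wedge\ph^kx\in[x,\ph^kx]$. The map $y\mapsto y'$ preserves the order, and $y'\le y\le\ph y\wedge\ph^{k+1}x=\ph y'$. So on a chain its fibers have at most $N(L)+1$ elements, and we conclude by induction on $k$.

(iii) By (ii), every interval has finite height. So among the joins of the finite non-empty subsets of a bounded set there is a maximal one, which is the join of the whole set. The same holds for meets. If an ideal $I$ has an upper bound and $x\in I$, the join of $\{y\in I:y\ge x\}$ is the greatest element of $I$.

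(iv) The meet of a bounded orbit is fixed. If $z$ is fixed, then all the intervals $[\ph^{-k}z,\ph^kz]$ are invariant.
\end{proof}

For $x\in L$ and an ideal $J$, we denote by $x\wedge J$ the greatest element of the ideal $J\cap\dn x$.

\subsection{Actions of bounded length}
Let a group $H$ act on a Garside lattice $L$, and fix $o\in L$. For $g,h\in H$, we define
\begin{gather*}
v(g)=\max\{k\in\Z:\ph^ko\le go\},\qquad \ell(g)=-v(g)-v(g^{-1}),\\
\delta(g,h)=v(gh)-v(g)-v(h).
\end{gather*}
In Example 1 with $o=1$, $v$ and $\ell$ are the usual infimum and canonical length. The least $k$ such that $go\le\ph^ko$ is $-v(g^{-1})$. We have $v(1)=0$ and $\delta(g,h)\ge0$. So $\ell(g)\ge0$, and for $\gamma,g,\gamma'\in H$
\begin{equation}\label{eq_lip}
v(\gamma)+v(\gamma')\le v(\gamma g\gamma')-v(g)\le-v(\gamma^{-1})-v(\gamma'^{-1}).
\end{equation}
The proof of the next lemma is a version of Bestvina's circumcenter argument \cite{bestvina,charney}.

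\begin{lem}\label{lem_bounded}
If $\ell$ is bounded on $H$, then there is a homomorphism $H\to\Z$ whose kernel fixes a point of $L$.
\end{lem}
\begin{proof}
For $x,y\in L$, let $j(y,x)$ be the least integer $j$ such that $y\le\ph^jx$, and let $n(y,x)$ be the height of $[y,\ph^{j(y,x)}x]$. Put $\rho(x)=\sup_{h\in H}n(ho,x)$. The function $\rho$ is invariant under $H$ and $\ph$. Since $\ell$ is bounded, $\rho(o)$ is finite by Lemma \ref{lem_basic}(ii). Let $C$ be the set on which $\rho$ is minimal.

Assume that $x,x'\in C$ are not comparable, and put $z=x\wedge x'$, so that $z<x$ and $z<x'$. For every $y$, we have $j(y,z)=\max(j(y,x),j(y,x'))$, hence $n(y,z)<n(y,x)$ or $n(y,z)<n(y,x')$. This gives $\rho(z)\le\rho(x)-1$, a contradiction.

So $C$ is a chain. It is invariant under $\ph^{\pm1}$ and its intervals are finite, so it is isomorphic to $\Z$. The group $H$ acts on it by translations, and this action gives the homomorphism.
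\end{proof}

\section{The classes of ideals form a lattice of finite height}
Let $L$ be a Garside lattice. Its ideals form a lattice under inclusion, in which the meet is the intersection. Every ideal satisfies $I\subseteq\ph I$ and $\bigcup_k\ph^kI=L$.

\begin{defn}
We write $I\preceq J$ if $I\subseteq\ph^kJ$ for some $k$. The \textbf{class} $[I]$ of an ideal $I$ is the set of ideals $J$ such that $I\preceq J\preceq I$. The set of classes, ordered by $\preceq$, is denoted by $\Cl(L)$.
\end{defn}

By Lemma \ref{lem_basic}(iii), the principal ideals form a class. It is the least class, and we denote it by $0$. The greatest class is $\infty=\{L\}$. A class $c$ is a $\ph$-invariant sublattice of the lattice of ideals, and it contains the interval $[J,\ph J]$ for every $J\in c$. Let $N(c)$ be the supremum of the heights of these intervals, so that $N(0)=N(L)$ and $N(\infty)=0$. In Example 2, the classes correspond to the subspaces of $K^d$ ordered by reverse inclusion, and $N$ is the dimension (compare \cite{hirai}).

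\begin{thm}\label{thm_classes}
If $c<c'$ in $\Cl(L)$, then $N(c')<N(c)$. The poset $\Cl(L)$ is a lattice of finite height, and every class $c\ne0,\infty$ is a Garside lattice with $N(c)<N(L)$.
\end{thm}
\begin{proof}
Let $J'\in c'$, and consider a chain of ideals $J'=K_0\subsetneq\dots\subsetneq K_m\subseteq\ph J'$. Choose $J\in c$ with $J\subseteq J'$, and for $n\ge0$ put $A_n=J'\cap\ph^nJ$. These ideals belong to $c$, they increase, their union is $J'$, and
\[A_{n+1}=J'\cap\ph A_n.\]
If $A_{n+1}=A_n$ for some $n$, this formula shows that the sequence is stationary, so $J'\in c$, which is false. Since the union of the $\ph A_n$ is $\ph J'$, the ideals $K_i\cap\ph A_n$ are distinct for large $n$. We obtain the chain
\[A_n\subsetneq A_{n+1}=K_0\cap\ph A_n\subsetneq\dots\subsetneq K_m\cap\ph A_n\subseteq\ph A_n,\]
so $m+1\le N(c)$. The case $c=0$ shows that $N$ takes only finite values, and the first statement follows.

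So the height of $\Cl(L)$ is at most $N(L)$. Since $\Cl(L)$ has a greatest element and has meets $[I]\wedge[J]=[I\cap J]$, it is a lattice. Finally, $\ph J\ne J$ when $J\ne L$, so a class $c\ne\infty$ has more than one element, and it satisfies (a), (b) and (c).
\end{proof}

We need two more properties of the classes. The first one corresponds, in Example 2, to the fact that subspaces are closed.

\begin{lem}\label{lem_closed}
Let $o\in L$ and $c\in\Cl(L)$. There is an ideal in $c$ which is contained in every ideal $K\in c$ such that $o\in K$.
\end{lem}
\begin{proof}
Let $J\in c$. The ideals $(J\vee\dn\ph^ko)\cap\ph J$ increase with $k$, they lie in the interval $[J,\ph J]$, which has finite height, and their union is $\ph J$. So $\ph J\subseteq J\vee\dn\ph^ko$ for some $k$. Let $K\in c$ contain $o$. For large $m$, we have $\ph^{-m}J\subseteq K$. Whenever this inclusion holds with $m>k$, we get
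\[\ph^{1-m}J\subseteq\ph^{-m}J\vee\dn\ph^{k-m}o\subseteq K.\]
Hence $\ph^{-k}J\subseteq K$.
\end{proof}

The second one replaces the use of the Zariski topology in \cite{tits}.

\begin{lem}\label{lem_general}
Let a group $H$ act on a lattice $P$ of finite height, with least element $0$ and greatest element $\infty$. Assume that $H$ has no finite orbit in $P\setminus\{0,\infty\}$. Let $A\subseteq P\setminus\{\infty\}$ and $B\subseteq P\setminus\{0\}$ be finite. Then there is $\gamma\in H$ such that $\gamma a\not\ge b$ and $\gamma^{-1}a\not\ge b$ for all $a\in A$ and $b\in B$.
\end{lem}
\begin{proof}
The lattice $P^A\times P^B$ has finite height. So its intervals, together with the empty set, are closed under intersection and satisfy the descending chain condition. It follows that the finite unions of intervals satisfy the descending chain condition. (Inside a given interval this holds by induction on the height, since a proper subset which is such a union is covered by finitely many smaller intervals.) So these unions are the closed sets of a Noetherian topology, and $H$ acts by homeomorphisms.

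Let $O$ be the orbit of the point $((a)_{a\in A},(b)_{b\in B})$, and let $Z$ be an irreducible component of the subspace $O$. There are finitely many components, so the stabilizer $H_0$ of $Z$ has finite index in $H$.

Assume that the lemma fails. Then every $\gamma$ satisfies $\gamma a\ge b$ or $\gamma b\le a$ for some $a,b$. So $O$ is covered by the finitely many intervals $\{z:z_a\ge b\}$ and $\{z:z_b\le a\}$, and one of them contains $Z$. If it is $\{z:z_a\ge b\}$, then the element $\bigwedge_{z\in Z}z_a$ is fixed by $H_0$. It lies above $b$ and below a translate of $a$, so it differs from $0$ and $\infty$, a contradiction. In the other case, $\bigvee_{z\in Z}z_b$ gives a contradiction in the same way.
\end{proof}

\section{Irreducible actions of unbounded length yield free subgroups}
Let a group $H$ act on a Garside lattice $L$, let $o\in L$, and let $v,\ell,\delta$ be as in Section 3.2. The intervals of $L$ may be infinite, so we take limits in an ultrapower. We fix a non-principal ultrafilter $\omega$ on $\N$, to which the words \textbf{almost all} refer. Let $L^\omega$ be the lattice of sequences in $L$, modulo equality for almost all $n$. It contains $L$ as the set of constant sequences. Let $L^*$ be the union of the intervals $[\ph^{-k}o,\ph^ko]$ of $L^\omega$, for $k\in\N$. A finite chain in $L^\omega$ gives a chain of the same length in almost every coordinate. So $L^*$ is a Garside lattice with $N(L^*)=N(L)$, and $H$ acts on it. This section is devoted to the proof of the following result.

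\begin{thm}\label{thm_free}
Assume that $\ell$ is unbounded on $H$ and that $H$ has no finite orbit in $\Cl(L^*)\setminus\{0,\infty\}$. Then $H$ contains a free group of rank $2$.
\end{thm}

\subsection{The image and the kernel of a sequence}
Let $\HH=H^{\N}$ be the group of sequences in $H$; it contains $H$ as the constant sequences. For $g,h\in\HH$, we denote by $\ell(g)$ and $\delta(g,h)$ the $\omega$-limits in $\N\cup\{+\infty\}$ of $\ell(g_n)$ and $\delta(g_n,h_n)$.

For $g\in\HH$, let $\bar g$ be the automorphism of $L^\omega$ with coordinates $\bar g_n=\ph^{-v(g_n)}g_n$. Then $\bar go\ge o$ and $\bar go\not\ge\ph o$. For an ideal $I$ of $L^*$, put
\[g_*(I)=\{y\in L^*: y\le\bar gx\text{ for some }x\in I\}.\]
Since $\bar g\ph^ko\ge\ph^ko$ for all $k$, this set is non-empty, and $g_*(L^*)=L^*$. Since $\bar g$ preserves joins and meets, $g_*(I)$ is an ideal and $g_*(I\cap J)=g_*(I)\cap g_*(J)$. Also $g_*$ commutes with $\ph$. So $g_*$ induces a map from $\Cl(L^*)$ to itself which preserves meets and fixes $\infty$.

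\begin{defn}
The \textbf{image} $\alpha(g)$ of $g\in\HH$ is the class $g_*(0)$, that is, the class of the ideal $I_g=\{y\in L^*:y\le\bar go\}$. The \textbf{kernel} $\kappa(g)$ is the least class $c$ such that $g_*(c)=\infty$.
\end{defn}

The kernel exists because $\Cl(L^*)$ has finite height, and $g_*(c)=\infty$ if and only if $c\ge\kappa(g)$. Since $\ph o\notin I_g$, we always have
\[\alpha(g)\ne\infty\quad\text{and}\quad\kappa(g)\ne0.\]

\begin{lem}\label{lem_calc}
Let $g,h\in\HH$ and $\gamma,\gamma'\in H$.
\begin{enumerate}
\item[(i)] $\alpha(\gamma g\gamma')=\gamma\alpha(g)$ and $\kappa(\gamma g\gamma')=\gamma'^{-1}\kappa(g)$.
\item[(ii)] $\delta(g,h)$ is finite if and only if $\alpha(h)\not\ge\kappa(g)$. In this case, $\alpha(gh)\ge\alpha(g)$.
\item[(iii)] $\ell(g)$ is finite if and only if $\alpha(g)=0$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) By \eqref{eq_lip}, $\overline{\gamma g\gamma'}=\ph^d\gamma\bar g\gamma'$ for some integer $d$. So $(\gamma g\gamma')_*=\gamma g_*\gamma'$ on classes.

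(ii) We claim that $g_*(I_h)=\{y\in L^*:y\le\bar g\bar ho\}$. One inclusion is clear. Conversely, let $y\in L^*$ with $y\le\bar g\bar ho$, and choose $m\ge0$ such that $y\le\ph^mo$. Then $x=\bar ho\wedge\ph^mo$ belongs to $I_h$, and $\bar gx=\bar g\bar ho\wedge\ph^m\bar go\ge y$. This proves the claim.

Now $\bar g_n\bar h_n=\ph^{\delta(g_n,h_n)}\,\overline{g_nh_n}$. If $\delta(g,h)$ is infinite, the claim gives $g_*(I_h)=L^*$, that is, $\alpha(h)\ge\kappa(g)$. If it is finite, the claim gives $g_*(I_h)=\ph^{\delta(g,h)}I_{gh}$. Then $g_*(\alpha(h))=\alpha(gh)\ne\infty$, so $\alpha(h)\not\ge\kappa(g)$, and $\alpha(gh)\ge g_*(0)=\alpha(g)$.

(iii) The least $m$ such that $\bar g_no\le\ph^mo$ is $\ell(g_n)$. If $\ell(g)$ is finite, then $\bar go\in L^*$ and $I_g$ is principal. Conversely, assume $I_g\subseteq\dn\ph^mo$ for some $m\ge0$. Then $\bar g_no\wedge\ph^{m+1}o\le\ph^mo$ for almost all $n$. By Lemma \ref{lem_basic}(i), applied to the ideal $\dn\bar g_no$ of $L$, we get $\ell(g_n)\le m$ for these $n$.
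\end{proof}

\subsection{Extremal sequences}
\begin{defn}
A sequence $g\in\HH$ is \textbf{extremal} if $\alpha(g)$ is a maximal element of the set $\{\alpha(h):h\in\HH\}$.
\end{defn}

These sequences play the role of the proximal elements of \cite{tits}. By Lemma \ref{lem_calc}, if $g$ is extremal then so is $\gamma g\gamma'$ for $\gamma,\gamma'\in H$, and
\begin{equation}\label{eq_ext}
\alpha(gh)=\alpha(g)\quad\text{if $g$ is extremal and $\delta(g,h)$ is finite.}
\end{equation}
The next lemma gives the uniform estimate on which the construction rests.

\begin{lem}\label{lem_uniform}
Let $f,g\in\HH$, with $g$ extremal and $\delta(f,g)$ finite. Then there is an integer $C$ such that $\delta(f,h)\le C$ for all $h\in\HH$ with $\alpha(h)=\alpha(g)$.
\end{lem}
\begin{proof}
Otherwise, for every $k\in\N$ there is $h^{(k)}\in\HH$ with $\alpha(h^{(k)})=\alpha(g)$ and $\delta(f,h^{(k)})\ge k$. All the ideals $I_{h^{(k)}}$ contain $o$, so by Lemma \ref{lem_closed} they contain a common ideal $J\in\alpha(g)$. For $j\in\N$, let $(a^{(j)}_n)_n$ be a sequence which represents $a^{(j)}=\ph^jo\wedge J$. Every element of $J$ lies below some $a^{(j)}$.

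Let $U_k$ be the set of integers $n\ge k$ such that
\[\delta(f_n,h^{(k)}_n)\ge k\quad\text{and}\quad a^{(j)}_n\le\bar h^{(k)}_no\ \text{ for all }j\le k.\]
Then $U_k\in\omega$. Let $k(n)$ be the largest $k$ such that $n\in U_k$, with $k(n)=0$ if there is none, and define $h\in\HH$ by $h_n=h^{(k(n))}_n$. If $n\in U_j$, then $k(n)\ge j$ and $n\in U_{k(n)}$, so $\delta(f_n,h_n)\ge j$ and $a^{(j)}_n\le\bar h_no$.

This holds for every $j$, so $\delta(f,h)$ is infinite and $J\subseteq I_h$. Thus $\alpha(h)\ge\alpha(g)$, and $\alpha(h)=\alpha(g)$ because $g$ is extremal. But then Lemma \ref{lem_calc}(ii) shows that $\delta(f,h)$ is finite, since $\delta(f,g)$ is. This is a contradiction.
\end{proof}

Given $s,t\in\HH$, we call the four symbols $s^{\pm1},t^{\pm1}$ the \textbf{letters}. An ordered pair of letters $(\sigma,\sigma')$ is \textbf{reduced} if $\sigma'$ is not the symbol $\sigma^{-1}$.

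\begin{lem}\label{lem_pair}
Under the assumptions of Theorem \ref{thm_free}, there are $s,t\in\HH$ such that every letter $\sigma$ is extremal with $\ell(\sigma)$ infinite, and $\delta(\sigma,\sigma')$ is finite for every reduced pair $(\sigma,\sigma')$.
\end{lem}
\begin{proof}
We apply Lemma \ref{lem_general} three times to $P=\Cl(L^*)$, and we use Lemma \ref{lem_calc} throughout. Since $\ell$ is unbounded, some sequence has a non-zero image. Since $P$ has finite height, there is an extremal $p\in\HH$ with $\alpha(p)\ne0$.

First, choose $\gamma_1\in H$ such that $\gamma_1^{\pm1}\alpha(p^{-1})\not\ge\kappa(p)$, and put $q=p\gamma_1p^{-1}$. Both numbers $\delta(p\gamma_1^{\pm1},p^{-1})$ are finite. So $\alpha(q)=\alpha(q^{-1})=\alpha(p)$ by \eqref{eq_ext}, and $q$ and $q^{-1}$ are extremal.

Next, choose $\gamma_2\in H$ such that $\gamma_2\alpha(q)\not\ge\kappa(q)$ and $\gamma_2^{-1}\alpha(q^{-1})\not\ge\kappa(q^{-1})$, and put $s=q\gamma_2$. These conditions say that $\delta(s,s)$ and $\delta(s^{-1},s^{-1})$ are finite.

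Finally, choose $\gamma_3\in H$ such that $\gamma_3^{\pm1}\alpha(s^{\epsilon})\not\ge\kappa(s^{\eta})$ for all $\epsilon,\eta\in\{1,-1\}$, and put $t=\gamma_3s\gamma_3^{-1}$. We have $\alpha(t^\epsilon)=\gamma_3\alpha(s^\epsilon)$ and $\kappa(t^\epsilon)=\gamma_3\kappa(s^\epsilon)$. So all the numbers $\delta(t^\epsilon,t^\epsilon)$, $\delta(s^\eta,t^\epsilon)$ and $\delta(t^\eta,s^\epsilon)$ are finite.

The image of each letter is a translate of $\alpha(p)$ by an element of $H$. So each letter $\sigma$ is extremal, and $\ell(\sigma)$ is infinite.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm_free}}]
Let $s,t$ be as in Lemma \ref{lem_pair}, and let $C\ge0$ be a constant given by Lemma \ref{lem_uniform} for all the twelve reduced pairs. We claim that for each reduced pair $(\sigma,\sigma')$ and almost all $n$,
\begin{equation}\label{eq_pp}
\text{for all }u\in H,\qquad\delta(\sigma'_n,u)\le C\ \Longrightarrow\ \delta(\sigma_n,\sigma'_nu)\le C.
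\end{equation}
If not, there is a counterexample $u_n$ for almost all $n$. These give $u\in\HH$ with $\delta(\sigma',u)\le C$ and $\delta(\sigma,\sigma'u)>C$. But $\alpha(\sigma'u)=\alpha(\sigma')$ by \eqref{eq_ext}, which contradicts the choice of $C$.

We can therefore fix $n$ such that \eqref{eq_pp} holds for all the reduced pairs and $\ell(\sigma_n)>2C$ for all the letters. Let $w=b_1\cdots b_m\in H$ be the value of a non-empty reduced word in $s_n^{\pm1},t_n^{\pm1}$. We have $\delta(b_m,1)=0$, so \eqref{eq_pp} and a descending induction give $\delta(b_i,b_{i+1}\cdots b_m)\le C$ for all $i$. By summation,
\[v(w)\le\sum_{i=1}^m\bigl(v(b_i)+C\bigr).\]
Adding the same inequality for the inverse word, we obtain
\[\ell(w)\ge\sum_{i=1}^m\bigl(\ell(b_i)-2C\bigr)>0.\]
So $w\ne1$, and $s_n,t_n$ freely generate a free subgroup of $H$.
\end{proof}

\section{Garside groups satisfy the Tits alternative}
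We deduce Theorem B from a statement on arbitrary actions. Its conclusion is analogous to Caprace's description of amenable groups acting on CAT(0) spaces \cite{caprace}.

\begin{thm}\label{thm_action}
Let $H$ be a group with no non-abelian free subgroup, which acts on a Garside lattice $L$. Then there are a subgroup $H_0$ of finite index, an integer $r$ and a homomorphism $\chi:H_0\to\Z^r$ such that every finitely generated subgroup of $\ker\chi$ fixes a point of $L$.
\end{thm}

For the induction, we need the analogue of the quotient by an invariant subspace.

\begin{lem}\label{lem_quotient}
Let a group $H$ act on a Garside lattice $L$ and fix a class $c\in\Cl(L)\setminus\{0,\infty\}$. Then $H$ fixes a class $c^\sharp\in\Cl(L^{\mathrm{op}})\setminus\{0,\infty\}$ with the following property: a finitely generated subgroup of $H$ which has a fixed point in $c$ and a fixed point in $c^\sharp$ has a fixed point in $L$.
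\end{lem}
\begin{proof}
The symbols $\le$ and $\wedge$ between elements refer to $L$. For $x\in L$, put
\[\Phi_x=\{y\in L:y\ge x\wedge J\text{ for some }J\in c\}.\]
Since $c$ is closed under finite intersections, $\Phi_x$ is an ideal of $L^{\mathrm{op}}$, and it contains $x$. We have $h\Phi_x=\Phi_{hx}$ for $h\in H$, and $\ph\Phi_x=\Phi_{\ph x}$. The equality $(x\wedge y)\wedge J=(x\wedge J)\wedge(y\wedge J)$ shows that
\begin{equation}\label{eq_filter}
\Phi_{x\wedge y}=\Phi_x\vee\Phi_y
\end{equation}
in the lattice of ideals of $L^{\mathrm{op}}$. In particular, $\ph^{-k}x\le y\le\ph^kx$ implies $\ph^k\Phi_x\subseteq\Phi_y\subseteq\ph^{-k}\Phi_x$. So all the $\Phi_x$ lie in one class $c^\sharp$, which is fixed by $H$.

If $c^\sharp=0$, then $\Phi_x$ has a least element $z$. Then $z\in\ph^{-k}J$ for all $k$ and all $J\in c$, so $c=\infty$. If $c^\sharp=\infty$, then $x\wedge J\le\ph^{-1}x$ for some $J\in c$. Then $J\subseteq\dn\ph^{-1}x$ by Lemma \ref{lem_basic}(i), so $c=0$. Hence $c^\sharp\ne0,\infty$.

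Let $K\le H$ be generated by a finite set $\Sigma=\Sigma^{-1}$, and assume that $K$ fixes an ideal $I\in c$ and a point of $c^\sharp$. We apply Lemma \ref{lem_basic}(iii),(iv) to the Garside lattice $c^\sharp$. For $y\in L$, the $K$-orbit of $\Phi_y$ is bounded, and its join is the join of finitely many ideals $\Phi_{hy}$. By \eqref{eq_filter}, this join is of the form $\Phi_x$. So $K$ fixes $\Phi_x$ for some $x\in L$.

For $h\in\Sigma$, we have $hx\in\Phi_{hx}=\Phi_x$. Every $J\in c$ contains $\ph^{-m}I$ for large $m$, and $\Sigma$ is finite. So there is $m$ such that $z=x\wedge\ph^{-m}I$ satisfies $z\le hx$ for all $h\in\Sigma$. Since $z\in\ph^{-m}I$ and $hI=I$, we get $z\le hx\wedge\ph^{-m}I=hz$. The same holds for $h^{-1}$, so $hz=z$, and $K$ fixes $z$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm_action}}]
We assume that the theorem holds for all Garside lattices $L'$ with $N(L')<N(L)$. If $\ell$ is bounded on $H$, we conclude by Lemma \ref{lem_bounded}. Otherwise, by Theorem \ref{thm_free}, a subgroup $H_1$ of finite index fixes a class $c\ne0,\infty$ of $L^*$. Let $c^\sharp$ be given by Lemma \ref{lem_quotient} for the action of $H_1$ on $L^*$.

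By Theorem \ref{thm_classes}, $c$ and $c^\sharp$ are Garside lattices, and $N(c)$ and $N(c^\sharp)$ are smaller than $N(L^*)=N(L)$. The induction hypothesis, applied to the two actions of $H_1$, gives two subgroups of finite index and two homomorphisms. Let $H_0$ be the intersection of these subgroups, and let $\chi$ be the product of these homomorphisms. A finitely generated subgroup of $\ker\chi$ has fixed points in $c$ and in $c^\sharp$, hence in $L^*$. So its orbit of $o$ is bounded, and it has a fixed point in $L$ by Lemma \ref{lem_basic}(iv).
\end{proof}

\begin{proof}[\textbf{Proof of Theorem B}]
Let $H$ be a subgroup of a quasi-Garside group $G$, with no non-abelian free subgroup. We apply Theorem \ref{thm_action} to the action of Example 1. This action is free, so $\ker\chi$ is trivial and $H_0$ embeds in $\Z^r$.
\end{proof}

\begin{cor}
Every subgroup of an Artin group of Euclidean type either contains a non-abelian free group or is finitely generated and virtually abelian.
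\end{cor}
\begin{proof}
By the first three main theorems of \cite{mcsul}, an irreducible Artin group of Euclidean type embeds in a group with a Garside structure of infinite type. The generators of this structure have weights bounded away from zero and the relations preserve the weight, so the monoid is atomic and the group is quasi-Garside. A finite direct product of quasi-Garside groups is quasi-Garside. So Theorem B applies.
\end{proof}

\section{Virtually abelian Garside groups are structure groups}
It remains to pass from the group to the monoid.

\begin{thm}\label{thm_vab}
Let $M$ be a quasi-Garside monoid whose group of fractions $G$ is finitely generated and virtually abelian. Then $M$ is the structure monoid of a solution.
\end{thm}

We show that the lattice $G$ is distributive, and then that $M$ satisfies the assumptions of Theorem \ref{thm_chou}. Let $A$ be a normal subgroup of finite index in $G$ which is free abelian of finite rank. We regard $A$ as a subgroup of $V=A\otimes\R$, and we use additive notation in $V$. We take $o=1$ in Example 1, and we put $w(x)=-v(x^{-1})$. Thus
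\[v(x)=\max\{k:\Delta^k\le x\},\qquad w(x)=\min\{k:x\le\Delta^k\}.\]
With the usual lattice structure on $\R$, the function $v$ preserves meets and the function $w$ preserves joins.

\subsection{The translation number}
For $a\in A$, the sequence $v(a^n)$ is superadditive and at most $nw(a)$. So the limit $\tau(a)=\lim v(a^n)/n$ exists, and $v(a)\le\tau(a)\le w(a)$. By \eqref{eq_lip}, $\tau$ is invariant under conjugation by $G$. We have $\tau(a^n)=n\tau(a)$ for $n\ge0$, and $\tau(ab)\ge\tau(a)+\tau(b)$ since $A$ is abelian. Hence $\tau$ extends to a concave, positively homogeneous and Lipschitz function on $V$.

The next lemma is related to the results of Lee and Lee \cite{lee} on summit sets of abelian subgroups.

\begin{lem}\label{lem_tau}
For every $a\in A$, we have $\tau(a)-1\le v(a)\le\tau(a)$.
\end{lem}
\begin{proof}
It is enough to show that $\Delta^k\le a$ for every integer $k<\tau(a)$. Let $a_1=a,a_2,\dots,a_m$ be the conjugates of $a$ in $G$. The maps $\beta_i:x\mapsto a_ix\Delta^{-k}$ are commuting automorphisms of the lattice $G$. So the sets $C_i=\{x:x\le\beta_ix\}$ are closed under meets and invariant under all the $\beta_j$.

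Fix $i$ and $x\in G$. Since $\tau(x^{-1}a_ix)>k$, we have $x\le\beta_i^nx$ for large $n$. Then
\[x'=x\wedge\beta_ix\wedge\dots\wedge\beta_i^{n-1}x\]
belongs to $C_i$, and it belongs to every $C_j$ which contains $x$. Doing this for $i=1,\dots,m$ in turn, we see that $\bigcap_iC_i$ is not empty. Left multiplication by an element of $G$ permutes the sets $C_i$, so their intersection is the whole of $G$. In particular $1\in C_1$, which gives $\Delta^k\le a$.
\end{proof}

A concave function on $V$ is differentiable on a dense set. Let $U$ be the set of points at which $\tau$ is differentiable, and for $u\in U$ let $\chi_u:V\to\R$ be the derivative at $u$. The linear forms $\chi_u$ are uniformly bounded, and $\chi_u(u)=\tau(u)$ by homogeneity. So, for all $a\in V$,
\begin{equation}\label{eq_deriv}
\tau(a)=\lim_{u\to a,\ u\in U}\chi_u(a).
\end{equation}

\subsection{The lattice $G$ is distributive}
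\begin{lem}\label{lem_hom}
For every $u\in U$, there is a lattice homomorphism $F_u:G\to\R$ such that $F_u(ax)=\chi_u(a)+F_u(x)$ for all $a\in A$ and $x\in G$.
\end{lem}
\begin{proof}
Write $\chi=\chi_u$, and choose $a_n\in A$ such that $a_n-nu$ is bounded in $V$. For a bounded sequence $r_n$ in $V$, we have
\[\tau(nu+r_n)=n\tau(u+r_n/n)=n\tau(u)+\chi(r_n)+o(1).\]
So $\tau(a_n+b)-\tau(a_n)$ tends to $\chi(b)$ for every $b\in A$. We define
\begin{align*}
F(x)&=\inf_{b\in A}\ \liminf_{n\to\infty}\ \bigl(v(a_nbx)-\tau(a_n)-\chi(b)\bigr),\\
F'(x)&=\sup_{b\in A}\ \limsup_{n\to\infty}\ \bigl(w(a_n^{-1}bx)+\tau(a_n)-\chi(b)\bigr).
\end{align*}
By \eqref{eq_lip} and Lemma \ref{lem_tau}, the numbers $v(a_nbx)-\tau(a_n+b)$ and $w(a_n^{-1}bx)+\tau(a_n-b)$ are bounded in terms of $x$ alone. So $F$ and $F'$ take finite values. The operations $\inf$ and $\liminf$ commute with the minimum of two terms, so $F$ preserves meets. In the same way, $F'$ preserves joins. Replacing $b$ by $ba$, we obtain
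\[F(ax)=\chi(a)+F(x),\qquad F'(ax)=\chi(a)+F'(x)\qquad(a\in A).\]

We show that $F$ also preserves joins. Both functions preserve the order, so
\begin{align}
F(x\vee y)+F(x\wedge y)&\ge F(x)+F(y),\label{eq_super}\\
F'(x\vee y)+F'(x\wedge y)&\le F'(x)+F'(y).\label{eq_sub}
\end{align}
Let $T$ be a transversal of $A$ in $G$ with $1\in T$, and put
\[D(x)=\sum_{t\in T}F(tx),\qquad D'(x)=\sum_{t\in T}F'(tx).\]
Given $x\in G$, write $tx=b_tt'$ with $b_t\in A$ and $t'\in T$. The map $t\mapsto t'$ is a permutation of $T$, so
\[D(x)-D(1)=\sum_{t\in T}\chi(b_t)=D'(x)-D'(1).\]
Thus $D-D'$ is constant. Left multiplications are lattice automorphisms, so $D'$ satisfies the inequality \eqref{eq_sub}, and hence so does $D$. On the other hand, the sum of the inequalities \eqref{eq_super} for the pairs $(tx,ty)$ is the opposite inequality for $D$. So each of them is an equality. For $t=1$, since $F(x\wedge y)=\min(F(x),F(y))$, this gives $F(x\vee y)=\max(F(x),F(y))$. We take $F_u=F$.
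\end{proof}

\begin{prop}\label{prop_distr}
The lattice $G$ is distributive.
\end{prop}
\begin{proof}
The maps $x\mapsto F_u(gx)$, for $u\in U$ and $g\in G$, are lattice homomorphisms to the distributive lattice $\R$. So it is enough to show that they separate the points of $G$. The relation of not being separated is an equivalence relation which is invariant under left multiplication. So its classes are the left cosets of a subgroup $K$.

Let $a\in K\cap A$. Then $\chi_u(a)=0$ for all $u\in U$, so $\tau(a)=\tau(a^{-1})=0$ by \eqref{eq_deriv}. By Lemma \ref{lem_tau}, $\Delta^{-1}\le a\le\Delta$. So $K\cap A$ is bounded, and so is $K$, which is a finite union of left translates of $K\cap A$. By Lemma \ref{lem_basic}(iv), $K$ has a fixed point in $G$. Hence $K$ is trivial.
\end{proof}

The passage from distributivity to a solution is due to Rump \cite{rump}. For completeness, we deduce it from Theorem \ref{thm_chou}.

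\begin{proof}[\textbf{Proof of Theorem \ref{thm_vab}}]
Let $X$ be the set of atoms of $M$. These are the elements which cover $1$ in $G$, and they divide $\Delta$. If $x_1,\dots,x_m$ are distinct atoms, then by distributivity $1<x_1<x_1\vee x_2<\dots<x_1\vee\dots\vee x_m\le\Delta$. So $n=|X|$ is at most $\|\Delta\|$. A divisor of $\Delta$ is a product of at most $\|\Delta\|$ atoms, so $M$ is Garside.

Let $x\ne y$ be atoms. They cover $x\wedge y=1$, so by distributivity $x\vee y$ covers $x$ and $y$. Therefore $x\backslash y=x^{-1}(x\vee y)$ is an atom. Let $R$ be the set of the $n(n-1)/2$ relations
\[x\,(x\backslash y)=y\,(y\backslash x),\]
one for each unordered pair of distinct atoms. If $x\backslash y=x\backslash y'$, then $x\vee y=x\vee y'$ and $x\wedge y=x\wedge y'$, so $y=y'$ by distributivity. So no word occurs twice in $R$.

We check that two words $xp$ and $yq$, with $x,y\in X$, which represent the same element $z\in M$ are equivalent modulo $R$, by induction on $\|z\|$. If $x=y$, we cancel $x$. Otherwise $z=(x\vee y)e$ for some word $e$. By induction, $p$ is equivalent to $(x\backslash y)e$ and $q$ to $(y\backslash x)e$, so $xp$ and $yq$ are equivalent. Hence $M=\operatorname{Mon}\langle X\mid R\rangle$, and Theorem \ref{thm_chou} applies.
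\end{proof}

\subsection{Proof of the main theorem}
\begin{proof}[\textbf{Proof of Theorem A}]
The implication (i)$\Rightarrow$(ii) is clear, and (ii)$\Rightarrow$(iii) is Proposition \ref{prop_ess}. The implications (iii)$\Rightarrow$(iv)$\Rightarrow$(v) hold in every group. Assume (v). By Theorem B, $G$ is finitely generated and virtually abelian, so (i) follows from Theorem \ref{thm_vab}.
\end{proof}

\begin{cor}
\textup{(i)} Let $G$ be the structure group of a solution $(X,S)$. Every quasi-Garside monoid with group of fractions $G$ is the structure monoid of a solution $(X',S')$, with $|X'|=|X|$.

\textup{(ii)} A Garside monoid which is not the structure monoid of a solution contains a free monoid of rank $2$.
\end{cor}
\begin{proof}
(i) follows from Theorem A and Proposition \ref{prop_ess}. For (ii), Theorem A gives elements $a,b$ of the group of fractions which freely generate a free group. Conjugation by $\Delta$ permutes the finitely many atoms, so there is a central power $z$ of $\Delta$ such that $az$ and $bz$ belong to the monoid. If two positive words in $az,bz$ have the same value, then the same words in $a,b$ differ by a central element of the free group $\langle a,b\rangle$. So the two words are identical.
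\end{proof}

\begin{rem}
In Theorem A, neither the atomicity nor the existence of $\Delta$ can be omitted. The additive monoid of non-negative rationals satisfies all the axioms of a quasi-Garside monoid except the former, and a free abelian monoid of infinite rank satisfies all of them except the latter. Their groups of fractions are abelian and not finitely generated.
\end{rem}

\begin{thebibliography}{99}
\bibitem{bestvina} M.~Bestvina, Non-positively curved aspects of Artin groups of finite type, Geom. Topol. 3 (1999), 269--302.
\bibitem{caprace} P.-E.~Caprace, Amenable groups and Hadamard spaces with a totally disconnected isometry group, Comment. Math. Helv. 84 (2009), 437--455.
\bibitem{charney} R.~Charney, J.~Meier, K.~Whittlesey, Bestvina's normal form complex and the homology of Garside groups, Geom. Dedicata 105 (2004), 171--188.
\bibitem{chou} F.~Chouraqui, Garside groups and Yang-Baxter equation, Comm. Algebra 38 (2010), 4441--4460. First version: ``Set-theoretical'' solutions of the quantum Yang-Baxter equation and a class of Garside groups, arXiv:0811.4064.
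\bibitem{deh_francais} P.~Dehornoy, Groupes de Garside, Ann. Sci. \'Ec. Norm. Sup. 35 (2002), 267--306.
\bibitem{deh_rc} P.~Dehornoy, Set-theoretic solutions of the Yang-Baxter equation, RC-calculus, and Garside germs, Adv. Math. 282 (2015), 93--127.
\bibitem{foundations} P.~Dehornoy, F.~Digne, E.~Godelle, D.~Krammer, J.~Michel, Foundations of Garside Theory, EMS Tracts in Mathematics 22 (2015).
\bibitem{drinf} V.~G.~Drinfeld, On some unsolved problems in quantum group theory, Lecture Notes in Math. 1510 (1992), 1--8.
\bibitem{etingof} P.~Etingof, T.~Schedler, A.~Soloviev, Set-theoretical solutions to the quantum Yang-Baxter equation, Duke Math. J. 100 (1999), 169--209.
\bibitem{gateva+van} T.~Gateva-Ivanova, M.~Van den Bergh, Semigroups of $I$-type, J. Algebra 206 (1998), 97--112.
\bibitem{haettel} T.~Haettel, Lattices, injective metrics and the $K(\pi,1)$ conjecture, arXiv:2109.07891.
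\bibitem{haettel_huang} T.~Haettel, J.~Huang, Lattices, Garside structures and weakly modular graphs, J. Algebra 656 (2024), 226--258.
\bibitem{haettel_osajda} T.~Haettel, D.~Osajda, Locally elliptic actions, torsion groups, and nonpositively curved spaces, arXiv:2110.12431.
\bibitem{hirai} H.~Hirai, Uniform modular lattices and affine buildings, Adv. Geom. 20 (2020), 375--390.
\bibitem{hoda} N.~Hoda, Crystallographic Helly groups, arXiv:2010.07407.
\bibitem{huang_osajda} J.~Huang, D.~Osajda, Helly meets Garside and Artin, Invent. Math. 225 (2021), 395--426.
\bibitem{jespers} E.~Jespers, J.~Okni\'nski, Monoids and groups of I-type, Algebr. Represent. Theory 8 (2005), 709--729.
\bibitem{lee} E.-K.~Lee, S.~J.~Lee, Abelian subgroups of Garside groups, arXiv:math/0609683.
\bibitem{martin} A.~Martin, The Tits alternative for two-dimensional Artin groups and Wise's power alternative, arXiv:2210.06369.
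\bibitem{martin_prz} A.~Martin, P.~Przytycki, Tits alternative for Artin groups of type FC, J. Group Theory 23 (2020), 563--573.
\bibitem{mcsul} J.~McCammond, R.~Sulway, Artin groups of Euclidean type, Invent. Math. 210 (2017), 231--282.
\bibitem{rump} W.~Rump, Right $l$-groups, geometric Garside groups, and solutions of the quantum Yang-Baxter equation, J. Algebra 439 (2015), 470--510.
\bibitem{tits} J.~Tits, Free subgroups in linear groups, J. Algebra 20 (1972), 250--270.
\bibitem{valiunas} M.~Valiunas, Abelian subgroups of Helly groups, arXiv:2210.11148.
\end{thebibliography}
\end{document}
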